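\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\maps}{\mathcal{E}}
\newcommand{\Lap}{\mathcal{D}}
\newcommand{\Asy}{\mathcal{F}}
\newcommand{\Op}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\amax}{\alpha_{\max}}
\newcommand{\amin}{\alpha_{\min}}
\newcommand{\dist}{\operatorname{dist}}

\title[Multifractal rigidity]{Thermodynamic formalism and multifractal rigidity of Birkhoff averages for expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse problem of multifractal analysis. For a generic smooth expanding circle map and a generic smooth potential, we prove that an arbitrarily short arc of the Birkhoff spectrum determines both the map and the potential: any other pair with the same arc and a unique maximizing measure is a smooth finite cover of an iterate of the given pair. In the same sense, a generic $C^2$ expanding map is determined by its Lyapunov spectrum. On an open and dense set, all deformations preserving the spectrum are trivial. These results establish a generic form of the multifractal rigidity proposed by Barreira, Pesin and Schmeling.
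\end{abstract}

\maketitle

\section{Introduction}

Given a map $f$ of the circle $\T:=\R/\Z$ and a continuous potential $\phi$, write $S_n\phi:=\sum_{i=0}^{n-1}\phi\circ f^i$. The Birkhoff spectrum of $(f,\phi)$ is the function
\[
b(\alpha):=\dim_H\left\{x\in\T:\lim_{n\to\infty}\frac1nS_n\phi(x)=\alpha\right\}\qquad(\alpha\in\R),
\]
where $\dim_H\emptyset:=0$. For $\phi=\log|f'|$ it is called the Lyapunov spectrum of $f$. Much is known about the passage from the system to its spectrum. For uniformly expanding maps and H\"older potentials, Barreira and Saussol \cite{BS} proved that $b$ obeys a conditional variational principle and is real-analytic. For interval maps with parabolic fixed points, the variational principle is due to Johansson et al.\ \cite{JJOP}, and Arima \cite{Arima} proved analyticity and strict monotonicity away from the flat part. See \cite{Arima2,Arima3} for parabolic rational maps and for maps with critical points.

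These results leave open how much of the system is recorded by this one analytic function. Barreira, Pesin and Schmeling \cite{BPS} proposed that a dynamical system can be restored from its multifractal spectra, and called this \emph{multifractal rigidity} (see also \cite{Barreira}). They verified it for Bernoulli measures of piecewise linear maps with two branches. Pollicott and Weiss \cite{PW} asked whether the function $t\mapsto P(t\phi)$, where $P$ is the topological pressure, determines a potential on a shift space. They obtained positive results for locally constant potentials and found exceptions. Further counterexamples were given by Barreira and Saraiva \cite{BSa}. To our knowledge, all positive results so far concern families with finitely many parameters. Does the spectrum determine a typical smooth potential? Does it determine a typical nonlinear map? Can a system be deformed without changing its spectrum? We address these three questions for expanding circle maps.

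For $2\le r\le\infty$ let $\maps^r$ be the space of $C^r$ maps $f:\T\to\T$ with $f'>1$, with the $C^r$ topology. A \emph{pair} is an element $(f,\phi)$ of $\maps^2\times C^1(\T)$. Let $M(f)$ be the set of $f$-invariant Borel probability measures, and let $\amin$ and $\amax$ be the minimum and the maximum of $\int\phi\,d\mu$ on $M(f)$. A measure attaining $\amax$ is called \emph{maximizing}. Two functions are \emph{cohomologous} if they differ by $v-v\circ f$ with $v$ Lipschitz.

Let $j\geq1$. We say that a pair $(\tilde f,\tilde\phi)$ \emph{covers the $j$-th iterate of} $(f,\phi)$ if there is a $C^2$ local diffeomorphism $\pi:\T\to\T$ such that
\begin{equation}\label{eq cover}
\pi\circ\tilde f=f^j\circ\pi\quad\text{and}\quad\tilde\phi\text{ is cohomologous to }\tfrac1j(S_j\phi)\circ\pi\text{ for }\tilde f.
\end{equation}
If $j=1$ and $\pi$ is a diffeomorphism, we call the pairs \emph{isomorphic}.

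\begin{example}\label{ex cover}
If \eqref{eq cover} holds, then the level sets of $(\tilde f,\tilde\phi)$ are the preimages under $\pi$ of those of $(f,\phi)$. Hence the two spectra are equal. For instance, for $f(x)=2x$ the potentials $\phi(x)$ and $\phi(3x)$ always have the same spectrum.
\end{example}

Our main theorem is a converse to this example. Objects attached to $(\tilde f,\tilde\phi)$ carry a tilde.

\begin{thm}\label{thm main}
For each $1\le r\le\infty$ there is a residual set $\mathcal R\subset\maps^{r+1}\times C^r(\T)$ with the following property. Let $(f,\phi)\in\mathcal R$ and let $(\tilde f,\tilde\phi)$ be any pair with a unique maximizing measure. Then the following are equivalent.
\begin{itemize}
\item[(1)] $b=\tilde b$ on some non-empty open subinterval of $(\amin,\amax)$.
\item[(2)] $b=\tilde b$ on $\R$.
\item[(3)] $(\tilde f,\tilde\phi)$ covers the $j$-th iterate of $(f,\phi)$ for some $j\ge1$.
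\end{itemize}
If these conditions hold and both pairs belong to $\mathcal R$, then we can take $j=1$. If in addition the degree of $f$ is prime, then the pairs are isomorphic.
\end{thm}

The second pair need not be close to the first, and its degree is not prescribed. The corresponding result for the map alone is the following.

\begin{thm}\label{thm lyapunov}
There is a residual set $\mathcal R'\subset\maps^2$ with the following property. Let $f\in\mathcal R'$, and let $\tilde f\in\maps^2$ have a unique invariant measure of minimal Lyapunov exponent. Then $f$ and $\tilde f$ have the same Lyapunov spectrum if and only if $\pi\circ\tilde f=f\circ\pi$ for a $C^2$ local diffeomorphism $\pi$. Two maps of prime degree in $\mathcal R'$ have the same Lyapunov spectrum if and only if they are $C^2$ conjugate.
\end{thm}

The residual sets are given by five explicit conditions (N1)--(N5). Four of them are stated in Section \ref{sec preliminary}. The first is:
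\begin{itemize}
\item[(N1)] $\amax-\phi$ is cohomologous to a non-negative Lipschitz function whose zero set is a single periodic orbit $O$.
\end{itemize}
It holds, for example, when $f(0)=0$ and $\phi(x)=\cos2\pi x$. This condition alone rules out deformations.

\begin{thm}\label{thm deformation}
The following statements hold.
\begin{itemize}
\item[(1)] Condition (N1) holds on an open and dense subset of $\maps^{r+1}\times C^r(\T)$ for each $1\le r\le\infty$. It holds for $(f,-\log f')$ for an open and dense set of $f\in\maps^2$.
\item[(2)] Let $(f_s,\phi_s)$, $s\in[0,1]$, be a continuous path of pairs with the same Birkhoff spectrum. If $(f_0,\phi_0)$ satisfies (N1), then all these pairs are isomorphic.
\end{itemize}
\end{thm}

Since (N1) implies uniqueness of the maximizing measure, the hypothesis on the second system in Theorems \ref{thm main} and \ref{thm lyapunov} holds on an open and dense set. We do not know whether it can be omitted. We also do not treat maps with parabolic points.

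The main difficulty is that the spectrum is an averaged quantity, in which no individual orbit is visible. We recover orbits from its behavior at the endpoint $\amax$. There the Legendre transform of $b$ has an expansion to all exponential orders, and the exponents are generated by the Birkhoff sums along the orbits homoclinic to $O$. The exponents accumulate, so the expansion is a distribution and not a Dirichlet series. It yields the homoclinic sums as an unlabeled set of numbers. The second difficulty is to find the labels. We show that the rates at which these numbers accumulate give the positions of the homoclinic points in the linearizing coordinate at $O$. An induction over scales then recovers the map.

Perturbation around a ground state is a classical method of statistical mechanics; see \cite{BLL} for zero temperature limits in dynamics. The idea of extracting local data from orbits that accumulate on homoclinic orbits appears in work on length and multiplier spectra by B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL} and by Ji and Xie \cite{JX}. In those problems the data of individual orbits are given from the start. The density of (N1) rests on theorems in ergodic optimization \cite{GSZ,HLMXZ,HXY} that follow the work of Contreras \cite{Contreras}.

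Section \ref{sec preliminary} describes the homoclinic orbits. Section \ref{sec thermodynamic} gives the expansion of the pressure. In Section \ref{sec multifractal} we reconstruct a pair from its spectrum. In Section \ref{sec generic} we show that our conditions are generic and deduce the three theorems.

\textbf{Notations.} We write $\mu(\psi):=\int\psi\,d\mu$, and $h(\mu)$ is the entropy of $\mu$. The invariant probability measure on a periodic orbit $O$ is $\mu_O$. Functions on $\T$ are also regarded as periodic functions on $\R$. The letter $C$ denotes positive constants that may change from line to line.

\section{Preliminary}\label{sec preliminary}

We freely use the standard properties of expanding circle maps: bounded distortion, shadowing, structural stability and the Ruelle--Perron--Frobenius theorem. We also need the following two results.

\begin{thm}[{\cite{BS}, see also \cite{Barreira}}]\label{thm BS}
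Let $(f,\phi)$ be a pair and $\alpha\in(\amin,\amax)$. Then
\[
b(\alpha)=\max\left\{\frac{h(\mu)}{\mu(\log f')}:\mu\in M(f),\ \mu(\phi)=\alpha\right\}>0.
\]
The function $q\mapsto P(q(\phi-\alpha)-b(\alpha)\log f')$ has minimum $0$, attained at a unique point $q(\alpha)$. The functions $b$ and $q$ are real-analytic on $(\amin,\amax)$.
\end{thm}

\begin{lemma}[Ma\~n\'e lemma, see \cite{CLT,Contreras}]\label{lemma mane}
For $f\in\maps^2$ and a Lipschitz function $\psi$, the function $\max_{\mu\in M(f)}\mu(\psi)-\psi$ is cohomologous to a non-negative Lipschitz function.
\end{lemma}

\begin{lemma}\label{lemma arc}
Let $\amin<\amax$. Then $q(\alpha)\to\infty$ as $\alpha\to\amax$. If $b=\tilde b$ on a non-empty open subinterval of $(\amin,\amax)$, then $(\tilde\alpha_{\min},\tilde\alpha_{\max})=(\amin,\amax)$ and $b=\tilde b$ on this interval.
\end{lemma}

\begin{proof}
The equilibrium measure of $q\phi-\beta\log f'$ has full support. By Lemma \ref{lemma mane}, its integral of $\phi$ lies in $(\amin,\amax)$. This integral is continuous in $(q,\beta)$ and increasing in $q$. For the measure $\mu_\alpha$ with parameters $(q(\alpha),b(\alpha))$ it equals $\alpha$. As $0\le b\le1$, it follows that $q(\alpha)$ tends to $+\infty$ at $\amax$ and to $-\infty$ at $\amin$. Thus $b'(\alpha)=-q(\alpha)/\mu_\alpha(\log f')$ is unbounded at both endpoints.

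Since $\tilde b$ vanishes outside $[\tilde\alpha_{\min},\tilde\alpha_{\max}]$, the two open intervals intersect. By analyticity $b=\tilde b$ on the intersection. Hence neither interval contains an endpoint of the other.
\end{proof}

Next, we describe the homoclinic orbits of a pair satisfying (N1). Let $d$ be the degree of $f$ and $p$ the period of $O$. Put
\[
\chi:=\mu_O(\log f'),\qquad\lambda:=e^{-p\chi},\qquad c_0:=\chi\cdot(\amax-\phi).
\]
Fix a Lipschitz function $c\ge0$ that is cohomologous to $c_0$ and vanishes exactly on $O$. Let $c_*>0$ be the minimum of $c$ on $f^{-1}(O)\setminus O$.

Let $F:\R\to\R$ be a lift of $f$, let $\tau(x):=x+1$, and let $G$ be the group of $C^2$ diffeomorphisms generated by $F$ and $\tau$. The topological conjugacy between $f$ and $x\mapsto dx$ identifies $G$ with
\begin{equation}\label{eq affine}
\{x\mapsto d^jx+a:j\in\Z,\ a\in\Z[1/d]\},
\end{equation}
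where $F$ becomes $x\mapsto dx$ and $\tau$ is unchanged. In particular, each $g\in G$ satisfies $F^kg=\tau^mF^l$ for some $k,l\ge0$ and $m\in\Z$. For a function $\psi$ on $\T$ set
\[
\psi[g](x):=S_k\psi(gx)-S_l\psi(x).
\]
This is well defined, because $g$ determines $k-l$ and the value is unchanged when $k$ and $l$ both increase by one. We have $\psi[gh]=\psi[g]\circ h+\psi[h]$ and $(v-v\circ f)[g]=v\circ g-v$.

Fix a lift $o$ of a point of $O$. Its stabilizer in $G$ is generated by a contraction $D=F^{-p}\tau^m$ with $D'(o)=\lambda$. Put
\[
V:=\lim_{n\to\infty}c[D^n],\qquad V_0:=\lim_{n\to\infty}c_0[D^n].
\]
These are sums along backward orbits that converge exponentially fast to $O$. The function $V$ is non-negative and Lipschitz, and $V_0$ is $C^1$ by termwise differentiation. Define
\begin{equation}\label{eq def H}
H_g:=c[g]+V\circ g-V=c_0[g]+V_0\circ g-V_0.
\end{equation}
Then $H_g$ is $C^1$, and
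\[
H_{gh}=H_g\circ h+H_h,\qquad H_D=0.
\]

The orbit $X:=Go$ is the dense set of all $x\in\R$ whose projection is eventually mapped into $O$. The \emph{action} of $x=go\in X$ is
\begin{equation}\label{eq def A}
A(x):=H_g(o)=V(x)+\sum_{n\ge0}c(F^nx).
\end{equation}
We have $A(o)=0$ and
\begin{equation}\label{eq cocycle}
A(gx)=A(x)+H_g(x)\qquad(g\in G,\ x\in X).
\end{equation}

A \emph{homoclinic orbit} is a sequence $(x_n)_{n\in\Z}$ in $\T$, not contained in $O$, such that $f(x_n)=x_{n+1}$, $x_n\in O$ for large $n$, and $\dist(x_n,O)\to0$ as $n\to-\infty$. We identify sequences that differ by a shift. A point $x\in X\setminus\{o\}$ gives the homoclinic orbit with $x_{-kp}=D^kx \bmod 1$ for $k\geq0$. This identifies the homoclinic orbits with the elements of the countably infinite set
\[
W:=(X\setminus\{o\})/\langle D\rangle.
\]
For $w=(x_n)\in W$ we have $A(w)=\sum_{n\in\Z}c(x_n)\ge c_*$. Let $\Gamma$ be the set of all non-empty finite sums of the numbers $A(w)$, repetitions allowed, and put
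\[
\Gamma_2:=\Gamma+\Gamma,\qquad\mm:=\sum_{w\in W}\delta_{A(w)}.
\]

The map $x\mapsto\lim_n\lambda^{-n}(D^nx-o)$ is a $C^2$ diffeomorphism of $\R$, since the logarithm of its derivative is the series $\sum_n\log(D'(D^nx)/\lambda)$, which converges locally in $C^1$. \emph{Unless stated otherwise, we use it as the coordinate on $\R$.} Thus $o=0$ and $D(x)=\lambda x$. Put
\[
\kappa(g):=H_g'(0).
\]
Replacing $g$ by $D^kgD^l$ multiplies $g(0)$ by $\lambda^k$ and $\kappa(g)$ by $\lambda^l$. For each $w\in W$ choose $g_w\in G$ with $g_w(0)\in w$, and write $x(w):=g_w(0)$ and $\kappa(w):=\kappa(g_w)$. Our remaining conditions are as follows.
\begin{itemize}
\item[(N2)] The family $(A(w))_{w\in W}$ is linearly independent over $\mathbb Q$.
\item[(N3)] The family $(\kappa(w))_{w\in W}$ is algebraically independent over the countable field $\mathbb F$ generated by $\lambda$ and $X$. In particular, $\kappa(w)\ne0$.
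\item[(N4)] There are $g_1,g_2\in G\setminus\langle D\rangle$ and $x\in X\setminus\{0\}$ such that the function $\Delta:=1/H_{g_1}'-1/H_{g_2}'$ satisfies $\limsup_{n}\lambda^{-n}|\Delta(\lambda^nx)-\Delta(0)|>0$.
\item[(N5)] No non-empty finite sum of elements of $X\setminus\{0\}$ is zero.
\end{itemize}
The next two lemmas use only (N1).

\begin{lemma}\label{lemma splitting}
Let $(w_j)$ be a sequence in $W$ with bounded action. After passing to a subsequence, there are $k\ge1$, $g_1,\dots,g_k\in G\setminus\langle D\rangle$ and integers $n_{i,j}$, tending to $\infty$ with $j$, such that $w_j$ is the class of $g_1D^{n_{1,j}}g_2\cdots D^{n_{k-1,j}}g_k(0)$ and
\begin{equation}\label{eq splitting}
A(w_j)=\sum_{i=1}^kA(g_i0)+\sum_{i=1}^{k-1}\lambda^{n_{i,j}}\big(\kappa(g_i)g_{i+1}(0)+o(1)\big).
\end{equation}
Consequently, $\Gamma$ and $\Gamma_2$ are closed, $\mm$ is locally finite on $\R\setminus\Gamma_2$, and the points of $\Gamma\setminus\Gamma_2$ are isolated in $\Gamma$.
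\end{lemma}

\begin{proof}
Choose $x_j\in w_j$ with $\lambda\le|x_j|\le1$. We may assume that $x_j\to x\ne0$. By \eqref{eq def A} and Fatou's lemma, $c$ is summable along the forward orbit of $x$. This orbit therefore converges to $O$, and it lands on $O$ because $O$ is repelling. Hence $x=g_1(0)$ with $g_1\notin\langle D\rangle$.

Put $y_j:=g_1^{-1}(x_j)$, so that $y_j\to0$. If $y_j=0$ infinitely often, we take $k=1$. Otherwise, \eqref{eq cocycle} gives
\[
A(x_j)=A(y_j)+A(g_10)+(\kappa(g_1)+o(1))y_j.
\]
Thus $\limsup A(y_j)\le\limsup A(x_j)-c_*$, and by induction the assertion holds for the classes of the $y_j$. In particular $y_j=\lambda^{n_{1,j}}(g_2(0)+o(1))$, where necessarily $n_{1,j}\to\infty$. This proves \eqref{eq splitting}.

The terms of a bounded sequence in $\Gamma$ are sums of boundedly many actions. So \eqref{eq splitting} shows that $\Gamma$, and hence $\Gamma_2$, is closed. If the $w_j$ are pairwise distinct, then $k\ge2$ and $\lim A(w_j)\in\Gamma_2$. This gives the last two statements.
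\end{proof}

\begin{lemma}\label{lemma identity}
Let $\Theta$ be a $C^1$ diffeomorphism of $\R$ with $\Theta(X)\subset X$. Suppose that $A\circ\Theta-A$ extends from $X$ to a continuous function $E$ on $\R$. If $\Theta(z)=z$, $\Theta'(z)=1$ and $E(z)=0$ for some $z\in\R$, then $\Theta$ is the identity.
\end{lemma}

\begin{proof}
The statement does not depend on the coordinate, and we use the original one. The set of points $z$ as in the statement is closed. It suffices to show that $\Theta$ is the identity near each such point, for then the set is also open.

Let $X_0$ be the lift of $O$ to $\R$ and $X_n:=F^{-n}(X_0)$. These sets increase to $X$. Given a small $\epsilon>0$, choose an open interval $J\ni z$ of length at most $1$ on which $|\Theta'-1|\le\epsilon$ and $|E|<c_*/2$. We show by induction that $\Theta$ fixes each $x\in J\cap X_n$.

If $n=0$, put $z':=z$. Otherwise, let $z'$ be the first point of $X_{n-1}\cup\{z\}$ met when moving from $x$ towards $z$. In both cases $\Theta(z')=z'$ and $|F^nx-F^nz'|\le d$. The point $y:=\Theta(x)\in X$ satisfies $|y-x|\le\epsilon|x-z'|$. By bounded distortion, $|F^ny-F^nx|\le C\epsilon$, where $C$ is independent of $n$ and $\epsilon$.

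Suppose that $y\ne x$. Since $F^nx\in X_0$ and $\epsilon$ is small, $F^ny\notin X_0$. Hence the orbit of $y$ visits $f^{-1}(O)\setminus O$ at some time $\geq n$. By \eqref{eq def A},
\[
E(x)=A(y)-A(x)\ge c_*-|V(y)-V(x)|-|S_nc(y)-S_nc(x)|\ge c_*-C\epsilon.
\]
For small $\epsilon$ this contradicts the choice of $J$. So $\Theta$ fixes the dense subset $J\cap X$ of $J$.
\end{proof}

Finally, we describe how (N1) can fail. A set $K\subset\T$ is \emph{porous} if every arc $I$ contains an arc of length $|I|/C$ disjoint from $K$. Such a set can be covered by $C\epsilon^{\eta-1}$ arcs of length $\epsilon$, for some $\eta>0$ and all small $\epsilon$.

\begin{lemma}\label{lemma loops}
Suppose that a pair has a unique maximizing measure and does not satisfy (N1). Then there are a porous compact set $K$, distinct points $y_0,y_1\in K$ with $f(y_0)=f(y_1)$, and $C,\eta>0$ with the following properties.
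\begin{itemize}
\item[(1)] $\amax-\phi$ is cohomologous to a Lipschitz function that vanishes on $K$.
\item[(2)] For every small $\epsilon>0$ there is $n\le C\epsilon^{\eta-1}$ such that for each $\omega\in\{0,1\}^{\mathbb N}$ some forward orbit $(f^ix)$ stays within $C\epsilon$ of $K$ and satisfies $\dist(f^{kn-1}x,y_{\omega_k})\le C\epsilon$ for all $k\ge1$. If $\omega$ is constant, we can take $f^nx=x$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma mane}, $\amax-\phi$ is cohomologous to a Lipschitz function $\psi\ge0$. Let $K$ be the set of points that lie on a two-sided orbit contained in $\{\psi=0\}$. It is compact, $f(K)=K$, and it carries the maximizing measure $\mu$. By uniqueness, every forward or backward orbit in $\{\psi=0\}$ accumulates on all points of the support of $\mu$.

Suppose that $K$ is finite. Then it is a single periodic orbit $O$. Let $v(x)$ be the minimum of $\sum_{n\ge1}\psi(x_{-n})$ over all backward orbits of $x$. This function is finite and Lipschitz, vanishes on $O$, and satisfies $v\circ f\le v+\psi$. Hence $\psi_1:=\psi+(v-v\circ f)/2\ge\psi/2$. If $\psi_1$ vanishes on the forward orbit of $x$, then $\psi$ vanishes and $v$ is constant on this orbit. The orbit accumulates on $O$, so $v(x)=0$ and $x\in K=O$. For small $\epsilon>0$, the function $(1-\epsilon)\sum_{n\ge0}\epsilon^n\psi_1\circ f^n$ is then Lipschitz, is cohomologous to $\psi$, and vanishes exactly on $O$. This is (N1), a contradiction.

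So $K$ is infinite. Then $f|_K$ is not injective. Otherwise its inverse would be a surjection that contracts small distances uniformly, and $K$ could be covered by a fixed number of arbitrarily small sets. This gives $y_0$ and $y_1$. Since $\mu$ is unique, $K$ misses an arc and all its preimages. By bounded distortion, $K$ is porous.

Take an $\epsilon$-dense subset $Y$ of $K$ that contains $y_0$, $y_1$ and $f(y_0)$, with $\#Y\le C\epsilon^{\eta-1}$. The forward orbit of $f(y_0)$ and a backward orbit of $y_i$ in $K$ have a common accumulation point. So there is a $C\epsilon$-pseudo-orbit $P_i$ in $Y$ from $f(y_0)$ to $y_i$. After deleting cycles, its length is at most $\#Y$. The blocks $P_1P_0$ and $P_0P_1$ have the same length $n\le2\#Y$, end at $y_0$ and $y_1$ respectively, and can be concatenated freely. Shadowing gives (2).
\end{proof}

\section{Thermodynamic formalism}\label{sec thermodynamic}

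In this section $(f,\phi)$ satisfies (N1). We first fix the meaning of an asymptotic expansion whose exponents accumulate.

Let $E$ be holomorphic on $\{\Re t>0\}$ and polynomially bounded on each half-plane $\{\Re t\ge\eta\}$, $\eta>0$. Then $E$ is the Laplace transform of a distribution $\check E$ supported in $[0,\infty)$, given by
\begin{equation}\label{eq inversion}
\langle\check E,\omega\rangle=\frac1{2\pi i}\int_{\Re t=1}E(t)\int\omega(x)e^{tx}\,dx\,dt\qquad(\omega\in C_c^\infty(\R)).
\end{equation}
For example, $e^{-\gamma t}$ corresponds to $\delta_\gamma$. For a closed set $\Sigma\subset[0,\infty)$, let $\Lap(\Sigma)$ be the space of those $E$ for which $\check E$ is supported in $\Sigma$. It is stable under differentiation and under multiplication by $t$. By \eqref{eq inversion}, it is stable under pointwise limits and under integration over a parameter, provided that the polynomial bounds are uniform. Products correspond to convolutions, so $\Lap(\Sigma)\Lap(\Sigma')\subset\Lap(\Sigma+\Sigma')$.

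\begin{lemma}\label{lemma PL}
If $E\in\Lap([0,\infty))$ and $E(\sigma)=O(e^{-N\sigma})$ as $\sigma\to+\infty$ along the real axis, then $\check E$ vanishes on $(-\infty,N)$.
\end{lemma}

\begin{proof}
For large $k$, the function $t^{-k}e^{Nt}E(t)$ is of exponential type on $\{\Re t\ge1\}$. It is bounded on the line $\Re t=1$ and on the ray $[1,\infty)$. By the Phragm\'en--Lindel\"of theorem it is bounded on the two quadrants between them. If $\omega$ is supported in $(-\infty,N)$, we may therefore move the line in \eqref{eq inversion} to $+\infty$, and the integral tends to zero.
\end{proof}

Let $\Asy(\Sigma)$ be the space of functions $B$, defined for large real $\sigma$, such that for each $N$ there is $E_N\in\Lap(\Sigma)$ with $B(\sigma)=E_N(\sigma)+O(e^{-N\sigma})$. By Lemma \ref{lemma PL}, the restrictions of the $\check E_N$ to $(-\infty,N)$ fit together into a distribution $\check B$. It is supported in $\Sigma$ and depends only on the function $B$. The space $\Asy(\Sigma)$ is stable under multiplication by $\sigma$, and $\Asy(\Sigma)\Asy(\Sigma')\subset\Asy(\Sigma+\Sigma')$. A function that can be approximated to every exponential order by elements of $\Asy(\Sigma)$ belongs to $\Asy(\Sigma)$.

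The sum of $\log f'-\chi$ over $O$ is zero. So this function is cohomologous to a $C^1$ function $u$ that vanishes on $O$. For real $t$ and $\beta$ put
\[
Q(t,\beta):=P(-tc-\beta u).
\]
Testing with $\mu_O$ in the variational principle gives $Q\ge0$.

\begin{thm}\label{thm pressure}
There is $\delta>0$ such that for all large $\sigma$ the function $Q$ extends holomorphically to $\{|t-\sigma|<2,\ |\beta|<2\}$, and $|Q|\le e^{-\delta\sigma}$ there. The function $Q(\sigma,0)$ and all partial derivatives of $Q$ at $(\sigma,0)$ belong to $\Asy(\Gamma)$. On $\R\setminus\Gamma_2$, the distribution of $Q(\cdot,0)$ equals $\mm/p$.
\end{thm}

\begin{proof}
\emph{Step 1: splitting the transfer operator.}
Let $U$ be a small neighborhood of $O$, consisting of $p$ arcs, such that $f$ is injective on $U$ and $U\subset f(U)$. Let $T:f(U)\to U$ be the inverse. On each arc it contracts by a factor at most $\varrho:=1/\min f'$. Fix a Lipschitz function $\zeta:\T\to[0,1]$ that has compact support in $U$ and equals $1$ near $O$. Note that $\zeta=0$ on $f^{-1}(O)\setminus O$. Let $2\delta>0$ be the minimum of $c$ on the support of $1-\zeta$.

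For complex $t,\beta$ with $\Re t>0$ and $|\beta|<2$, put $\Omega:=e^{-tc-\beta u}$. On Lipschitz functions define
\[
\Op\psi(x):=\sum_{f(y)=x}\Omega(y)\psi(y),\qquad\Op_0\psi:=\Op(\zeta\psi),\qquad\Op_1:=\Op-\Op_0.
\]
The constants below do not depend on $t$ or $\beta$. We have
\begin{equation}\label{eq L1}
\|\Op_1\|\le C(1+|t|)e^{-2\delta\Re t}.
\end{equation}
For $n\ge1$, the function $\Op_0^n\psi$ equals $(\psi\circ T^n)\prod_{i=1}^n(\zeta\Omega)\circ T^i$ on $f(U)$ and vanishes elsewhere. Since $c\ge0$, $u=0$ on $O$, and $T$ contracts towards $O$, the product is bounded by $C$ and has Lipschitz constant at most $C(1+|t|)$. Hence $\|\Op_0^n\|\le C(1+|t|)$. On the invariant subspace of functions vanishing on $O$, the bound improves to $C(1+|t|)\varrho^n$. On the quotient $\mathbb C^O$, the operator $\Op_0$ is a cyclic permutation.

It follows that $R(z):=(z-\Op_0)^{-1}$ is holomorphic on the connected set
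\[
Z:=\{z\in\mathbb C:|z|>\varrho,\ z^p\ne1\},
\]
and that $1$ is an algebraically simple eigenvalue. Solving first in the quotient and then in the subspace, we get
\begin{equation}\label{eq resolvent}
\|R(z)\|\le C(1+|t|)^2
\end{equation}
locally uniformly on $Z$, and also uniformly for $|z|\ge2$. Let $\psi_0:=\prod_{i\ge1}(\zeta\Omega)\circ T^i$, extended by zero outside $f(U)$. Then $\Op_0\psi_0=\psi_0$, $\mu_O\circ\Op_0=\mu_O$ and $\mu_O(\psi_0)=1$.

\emph{Step 2: the perturbation series.}
Fix a small circle $\mathcal C$ around $1$. Suppose that $|\epsilon|\le e^{2\delta\Re t}/(C(1+|t|)^3)$ with $C$ large. By \eqref{eq L1}, \eqref{eq resolvent} and the Neumann series, $\Op_0+\epsilon\Op_1$ has no spectrum on $\mathcal C$ or on the real half-line to the right of $\mathcal C$. By analytic perturbation theory \cite{Kato}, its spectrum inside $\mathcal C$ is a simple eigenvalue $z_\epsilon$, holomorphic in $(t,\beta,\epsilon)$. Cauchy's estimates give
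\begin{equation}\label{eq series}
\log z_\epsilon=\sum_{j\ge1}q_j(t,\beta)\epsilon^j,\qquad|q_j(t,\beta)|\le\big(C(1+|t|)^3e^{-2\delta\Re t}\big)^j.
\end{equation}
For large real $t$ and real $\beta$ we may take $\epsilon=1$. The number $e^{Q(t,\beta)}\ge1$ is an eigenvalue of $\Op$, so it equals $z_1$. Thus $Q=\sum_jq_j$, which proves the first assertion.

For $j\geq1$ and $k=1,2$ set
\[
M_j(z):=\mu_O\big(\Op_1(R(z)\Op_1)^{j-1}\psi_0\big),\qquad N_{j,k}:=\frac1{2\pi i}\int_{\mathcal C}\frac{M_j(z)}{(z-1)^k}\,dz.
\]
On $\mathcal C$ we have
\[
\mu_O\big((z-\Op_0-\epsilon\Op_1)^{-1}\psi_0\big)=\frac1{z-1}+\sum_{j\ge1}\frac{\epsilon^jM_j(z)}{(z-1)^2}.
\]
The product of the left side with $z-z_\epsilon$ is holomorphic inside $\mathcal C$. Integrating this product gives
\[
(z_\epsilon-1)\Big(1+\sum_{j\ge1}\epsilon^jN_{j,2}\Big)=\sum_{j\ge1}\epsilon^jN_{j,1}.
\]
Therefore $q_j-N_{j,1}$ is a polynomial in the $N_{l,k}$ all of whose monomials have degree at least two.

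\emph{Step 3: the exponents.}
For $|z|>1$, substitute $R(z)=\sum_{n\ge0}z^{-n-1}\Op_0^n$ into $M_j(z)$. The resulting series converges with a uniform polynomial bound in $t$. Each term $\mu_O(\Op_1\Op_0^{n_1}\Op_1\cdots\Op_1\psi_0)$ is a finite sum over backward orbits that start in $O$ and eventually follow $T$. Continued forwards along $O$, such an orbit is a homoclinic orbit $w=(x_n)$. It comes with the set $I$ of the $j$ times at which $\Op_1$ was used. It depends on $t$ only through the factor $e^{-tA(w)}$, and the total coefficient of $w$ is
\[
m_{j,w}(z,\beta):=\frac{e^{-\beta\sum_nu(x_n)}}p\sum_{I\subset\Z,\ \#I=j}z^{\min I-\max I}\prod_{n\in I}(1-\zeta(x_n))\prod_{n\notin I}\zeta(x_n).
\]
The requirement $x_{\max I+1}\in O$ need not be imposed in this sum. If it fails, then $x_n\in f^{-1}(O)\setminus O$ for some $n>\max I$, and the term is zero.

Only finitely many $n$ satisfy $\zeta(x_n)\ne1$, so $m_{j,w}$ is a polynomial in $1/z$. It vanishes unless $A(w)\ge2j\delta$, and
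\begin{equation}\label{eq total}
\sum_{j\ge1}m_{j,w}(1,0)=\frac1p\Big(1-\prod_n\zeta(x_n)\Big)=\frac1p.
\end{equation}

By Lemma \ref{lemma splitting}, we conclude for $|z|>1$ that $M_j(z)$, as a function of $t$, belongs to $\Lap(\Gamma)$. On $\R\setminus\Gamma_2$ its distribution is the locally finite sum $\sum_wm_{j,w}(z,\beta)\delta_{A(w)}$. By \eqref{eq inversion} and \eqref{eq resolvent}, the pairing of this distribution with any test function is holomorphic in $z\in Z$. So both statements hold on all of $Z$, and in particular on $\mathcal C$.

Hence $N_{j,k}\in\Lap(\Gamma)$ and $q_j-N_{j,1}\in\Lap(\Gamma_2)$. Thus $q_j(\cdot,\beta)\in\Lap(\Gamma)$, and on $\R\setminus\Gamma_2$ its distribution is $\sum_wm_{j,w}(1,\beta)\delta_{A(w)}$. By Cauchy's formula, the partial derivatives of $q_j$ at $(t,0)$ also belong to $\Lap(\Gamma)$. By \eqref{eq series}, the tail $\sum_{j>J}q_j$ and each of its derivatives are $O(e^{-J\delta\sigma})$ at $(\sigma,0)$. Together with \eqref{eq total}, this proves the remaining assertions.
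\end{proof}

\section{Multifractal analysis}\label{sec multifractal}

We now pass from the pressure to the spectrum. For small $a>0$ write
\[
\beta(a):=b(\amax-a).
\]

\begin{prop}\label{prop legendre}
Suppose that (N1) holds. As $a\to0$, we have $\beta(a)=O(a\log(1/a))$ and $\beta'(a)\to\infty$. There is $B\in\Asy(\Gamma)$ such that
\begin{equation}\label{eq legendre}
B(\beta'(a))=\beta(a)-a\beta'(a)
\end{equation}
for all small $a$. On $\R\setminus\Gamma_2$ we have $\check B=\mm/|\log\lambda|$.
\end{prop}

\begin{proof}
With $q=\chi t$ and $\alpha=\amax-a$, Theorem \ref{thm BS} reads
\begin{equation}\label{eq minimum}
\chi\beta(a)=\min_t\{Q(t,\beta(a))+\chi ta\}.
\end{equation}
Testing with $t=\delta^{-1}\log(1/a)$ gives the first estimate.

By Lemma \ref{lemma arc}, the minimizer $t=t(a)$ tends to $\infty$. It satisfies $\chi a=-Q_t(t,\beta(a))$. Put $\sigma:=\beta'(a)$ and $\xi:=t-\sigma$. Differentiating \eqref{eq minimum} gives $(\chi-Q_\beta)\sigma=\chi t$. By Theorem \ref{thm pressure} and Cauchy's estimates, $Q_\beta=O(e^{-\delta t})$. So $\xi\to0$ and $\sigma\to\infty$. These identities say that $(\xi,\beta(a))$ is a fixed point of
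\[
Y_\sigma(\xi,\beta):=\chi^{-1}\big(-\sigma Q_\beta,\ Q-(\sigma+\xi)Q_t\big),
\]
where $Q$ and its derivatives are evaluated at $(\sigma+\xi,\beta)$.

On $[-1,1]^2$, the map $Y_\sigma$ and its derivative have norm at most $e^{-\delta\sigma/2}$ for large $\sigma$. So it has a unique fixed point there, and this point equals $Y_\sigma^n(0,0)+O(e^{-n\delta\sigma/2})$.

Let $R$ be $Q$ or one of its partial derivatives. If $\xi_1,\beta_1\in\Asy(\Gamma)$ are $O(e^{-\delta\sigma/2})$, then Theorem \ref{thm pressure} and Taylor's formula, taken to arbitrarily high order, show that
\begin{equation}\label{eq taylor}
R(\sigma+\xi_1(\sigma),\beta_1(\sigma))-R(\sigma,0)\in\Asy(\Gamma_2).
\end{equation}
By induction, both coordinates of $Y_\sigma^n(0,0)$ belong to $\Asy(\Gamma)$. The same is then true of the fixed point. Define $B(\sigma)$ to be the value of $(Q-\xi Q_t)/\chi$ at the fixed point. Then \eqref{eq legendre} holds, and \eqref{eq taylor} gives $B-Q(\cdot,0)/\chi\in\Asy(\Gamma_2)$. Since $p\chi=|\log\lambda|$, Theorem \ref{thm pressure} completes the proof.
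\end{proof}

\begin{cor}\label{cor actions}
Suppose that $(f,\phi)$ satisfies (N1), that $(\tilde f,\tilde\phi)$ has a unique maximizing measure, and that $b=\tilde b$ on a non-empty open subinterval of $(\amin,\amax)$. Then $(\tilde f,\tilde\phi)$ satisfies (N1), $\tilde\Gamma=\Gamma$, and
\begin{equation}\label{eq masses}
\tilde\mm/|\log\tilde\lambda|=\mm/|\log\lambda|\quad\text{on }\R\setminus\Gamma_2.
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{lemma arc}, $\tilde\alpha_{\max}=\amax$ and $\tilde\beta=\beta$. Suppose that the second pair does not satisfy (N1), and apply Lemma \ref{lemma loops} to it. The set of points whose orbits stay within $C\epsilon$ of $K$ has topological entropy at least $(\log2)/n$. So there is $\mu\in M(\tilde f)$ with $h(\mu)\ge\epsilon^{1-\eta}/C$ and $a:=\amax-\mu(\tilde\phi)\le C\epsilon$. By mixing in a non-maximizing measure with weight $\epsilon$, we may assume that $a>0$. Theorem \ref{thm BS} and Proposition \ref{prop legendre} then give
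\[
\epsilon^{1-\eta}\le C\beta(a)\le C\epsilon\log(1/\epsilon),
\]
which is false for small $\epsilon$.

So both pairs satisfy (N1). Since $\beta'$ is continuous and tends to $\infty$, \eqref{eq legendre} shows that $B=\tilde B$ for all large $\sigma$. Hence the identity in \eqref{eq masses} holds outside $\Gamma_2\cup\tilde\Gamma_2$.

Let $\gamma_0:=\min\{c_*,\tilde c_*\}$. Both $\Gamma$ and $\tilde\Gamma$ miss $[0,\gamma_0)$. If they agree on $[0,n\gamma_0)$, then $\Gamma_2$ and $\tilde\Gamma_2$ agree on $[0,(n+1)\gamma_0)$. The remaining points of $\Gamma$ and $\tilde\Gamma$ in this interval are the atoms of $\mm$ and $\tilde\mm$ outside $\Gamma_2$, and these agree too. By induction, $\tilde\Gamma=\Gamma$.
\end{proof}

The positions of the homoclinic points are stored in the fine structure of $\Gamma$. For non-zero real numbers we write $y\equiv y'$ if $y/y'\in\lambda^\Z$.

\begin{lemma}\label{lemma tangent}
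Suppose that (N1)--(N3) hold, and let $\gamma=A(w_1)+\dots+A(w_k)$. Let $\gamma_j\in\Gamma$ and let $N_j\to\infty$ be integers such that $\lambda^{-N_j}(\gamma_j-\gamma)\to z\ne0$.
\begin{itemize}
\item[(1)] If $k=2$, then $z\equiv\kappa(w_1)x(w_2)$ or $z\equiv\kappa(w_2)x(w_1)$.
\item[(2)] If (N5) holds, then $z=\sum_{i=1}^k\kappa(w_i)y_i$ for some $y_1,\dots,y_k\in X$.
\end{itemize}
\end{lemma}

\begin{proof}
Along a subsequence, $\gamma_j$ is a sum of a fixed number of actions. Apply Lemma \ref{lemma splitting} to each summand. The actions of all the resulting pieces add up to $\gamma$. By (N2), their classes are $w_1,\dots,w_k$ in some order. Hence
\[
\gamma_j-\gamma=\sum_{i\in I}\lambda^{n_{i,j}}\big(\kappa(w_i)x(w_{i'})+o(1)\big),
\]
where $I\subset\{1,\dots,k\}$ is non-empty, $\#I\le k-1$, and $i'\ne i$ is the index of the piece that follows the piece $i$. For $k=2$ there is exactly one term, which gives (1).

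In general, let $n_j:=\min_in_{i,j}$. Along a further subsequence, $\lambda^{-n_j}(\gamma_j-\gamma)$ tends to $z':=\sum_i\kappa(w_i)y_i$, where the $y_i\in X$ are not all zero. Collect the terms that belong to the same class. By (N5), at least one class has a non-zero coefficient, so $z'\ne0$ by (N3). Therefore $z\equiv z'$. As $\lambda X=X$, this gives (2).
\end{proof}

\begin{thm}\label{thm reconstruction}
Suppose that $(f,\phi)$ satisfies (N1)--(N4), that $(\tilde f,\tilde\phi)$ has a unique maximizing measure, and that $b=\tilde b$ on a non-empty open subinterval of $(\amin,\amax)$.
\begin{itemize}
\item[(1)] If $(f,\phi)$ satisfies (N5), then \eqref{eq cover} holds for some $j$ and $\pi$.
\item[(2)] If $(\tilde f,\tilde\phi)$ satisfies (N1) and (N2), then \eqref{eq cover} holds with $j=1$. If moreover $d$ is prime, then the pairs are isomorphic.
\end{itemize}
\end{thm}

\begin{proof}
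Corollary \ref{cor actions} applies. By (N2), the numbers $A(w)$ are distinct and form the set $\Gamma\setminus\Gamma_2$. In particular, they are isolated in $\Gamma$. By \eqref{eq masses}, there is an integer $m\ge1$ such that $\tilde\lambda=\lambda^m$ and each set
\[
\tilde W(w):=\{v\in\tilde W:\tilde A(v)=A(w)\}\qquad(w\in W)
\]
has exactly $m$ elements. For $v\in\tilde W$ and $y\in\tilde X\setminus\{0\}$, \eqref{eq cocycle} gives
\begin{equation}\label{eq two}
\tilde A\big(\tilde g_v(\lambda^{mn}y)\big)=\tilde A(v)+\tilde A(y)+\lambda^{mn}\big(\tilde\kappa(v)y+o(1)\big)\qquad(n\to\infty).
\end{equation}
For large $n$, the left side belongs to $\Gamma$.

\emph{Step 1: $\tilde\kappa(v)\ne0$ for all $v\in\tilde W(w)$.}
By Lemma \ref{lemma splitting} and (N2), a sequence of distinct classes in $\tilde W$ whose actions tend to $2A(w)$ splits, along a subsequence, into exactly two pieces from $\tilde W(w)$. So there is $\epsilon>0$ such that all but finitely many classes with $|\tilde A-2A(w)|\le\epsilon$ contain a point $\tilde g_v(\lambda^{mn}\tilde x(v'))$ with $v,v'\in\tilde W(w)$ and $n\ge0$.

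Let $\nu(N)$ be the number of classes in $\tilde W$ with $\lambda^N\le|\tilde A-2A(w)|\le\epsilon$. By \eqref{eq two}, each of the $m^2$ choices of $(v,v')$ contributes at most $N/m+O(1)$ to $\nu(N)$. If $\tilde\kappa(v)=0$, its contribution minus $N/m$ tends to $-\infty$. In that case $\nu(N)-mN\to-\infty$.

On the other hand, consider the numbers
\[
A\big(g_w(\lambda^nx(w))\big)=2A(w)+\lambda^n\big(\kappa(w)x(w)+o(1)\big).
\]
They are distinct for large $n$, and each is the action of $m$ classes in $\tilde W$. So $\nu(N)\ge mN-O(1)$. This proves the claim.

\emph{Step 2: a dichotomy.}
Let $v\in\tilde W(w)$ and $v'\in\tilde W(w')$. By \eqref{eq two}, Step 1 and Lemma \ref{lemma tangent}(1),
\[
\tilde\kappa(v)\tilde x(v')\equiv\kappa(w)x(w')\quad\text{or}\quad\tilde\kappa(v)\tilde x(v')\equiv\kappa(w')x(w).
\]
In particular, $\tilde\kappa(v)\tilde x(v)\equiv\kappa(w)x(w)$. Divide by this relation. We find that at least one of the two functions
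\[
v\mapsto\tilde x(v)/x(w),\qquad v\mapsto\tilde x(v)/\kappa(w),
\]
from $\bigcup_w\tilde W(w)$ to $\R^*/\lambda^\Z$, takes the same value at $v$ and $v'$. Hence one of them is constant. Indeed, suppose that the first separates $v_1$ from $v_2$. Then it separates every $v$ from $v_1$ or from $v_2$, so the second takes the same value at $v_1$, $v_2$ and $v$.

Multiply the linearizing coordinate of the second pair by a non-zero real number, so that the constant value becomes $1$. This does not change the products $\tilde\kappa(v)\tilde x(v)$. A coset of $\lambda^\Z$ consists of exactly $m$ cosets of $\tilde\lambda^\Z$. Thus one of the following statements holds for all $w\in W$:
\begin{align}
\{y\in\tilde X:\tilde A(y)=A(w)\}&=\lambda^\Z x(w),\quad\text{and }\tilde\kappa\equiv\kappa(w)\text{ on }\tilde W(w);\label{eq direct}\\
\{y\in\tilde X:\tilde A(y)=A(w)\}&=\lambda^\Z\kappa(w).\label{eq reversed}
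\end{align}

\emph{Step 3: \eqref{eq reversed} is impossible.}
This alternative corresponds to a reversal of time. Suppose that it holds. Then $\kappa(g)\in\tilde X$ and $\tilde A(\kappa(g))=A(g0)$ for all $g\in G\setminus\langle D\rangle$.

Fix $x=h(0)\in X\setminus\{0\}$ with $h\in G$, and choose $\tilde h\in\tilde G$ with $\tilde h(0)=\kappa(h)$. Put $\ell:=h'(0)/\tilde h'(0)$. For $g\in G\setminus\langle D\rangle$, the cocycle identity gives
\begin{equation}\label{eq kappa}
\kappa(gD^nh)=\kappa(h)+\lambda^nh'(0)H_g'(\lambda^nx).
\end{equation}
For large $n$, the point $y_n:=\tilde h^{-1}(\kappa(gD^nh))$ lies in $\tilde X$, and $\lambda^{-n}y_n\to\ell\kappa(g)\neq0$. Moreover,
\[
\tilde A(y_n)=A(gD^nx)-\tilde H_{\tilde h}(y_n)\longrightarrow A(g0)+A(x)-A(x)=A(g0).
\]
As $A(g0)$ is isolated in $\Gamma$, we have $\tilde A(y_n)=A(g0)$ for large $n$. So $y_n\equiv\kappa(g)$ by \eqref{eq reversed}. The convergent sequence $\lambda^{-n}y_n$ is therefore eventually constant, that is, $y_n=\lambda^n\ell\kappa(g)$.

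Since $\tilde h$ is $C^2$, we can expand $\tilde h(y_n)$ to second order and compare with \eqref{eq kappa}. This yields
\[
H_g'(\lambda^nx)=\kappa(g)+C_x\lambda^n\kappa(g)^2+o(\lambda^n),\qquad C_x:=\frac{\tilde h''(0)\ell^2}{2h'(0)}.
\]
Thus $1/H_g'(\lambda^nx)-1/H_g'(0)=-C_x\lambda^n+o(\lambda^n)$, where $C_x$ does not depend on $g$. This contradicts (N4).

\emph{Step 4: $\tilde X=X$ and $\tilde A=A$.}
By \eqref{eq direct}, $X\subset\tilde X$ and $\tilde A=A$ on $X$. Let $y\in\tilde X\setminus\{0\}$. In case (2) we have $\tilde A(y)\in\Gamma\setminus\Gamma_2$, so $y\in X$ by \eqref{eq direct}.

In case (1), write $\tilde A(y)=A(w_1)+\dots+A(w_k)$ and put $\mathbb F':=\mathbb F(\kappa(w_1),\dots,\kappa(w_k))$. Let $w\notin\{w_1,\dots,w_k\}$ and $v\in\tilde W(w)$. By \eqref{eq two}, \eqref{eq direct} and Lemma \ref{lemma tangent}(2), there is $y_w\in X$ such that $\kappa(w)(y-y_w)\in\mathbb F'$. If $y\notin X$, it follows that $\kappa(w)\in\mathbb F'(y)$ for all these $w$. But $\mathbb F'(y)$ has transcendence degree at most one over $\mathbb F'$, and this contradicts (N3).

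\emph{Step 5: $\tilde G\subset G$.}
Let $\tilde g\in\tilde G$. Choose $g\in G$ with $g(0)=\tilde g(0)$ and put $\Theta:=g^{-1}\tilde g$. This diffeomorphism preserves $X$ and fixes $0$. By \eqref{eq cocycle}, $A\circ\Theta-A$ extends to the continuous function $\tilde H_{\tilde g}+H_{g^{-1}}\circ\tilde g$, which vanishes at $0$.

For $x\in X\setminus\{0\}$ we obtain $A(\Theta(\lambda^nx))\to A(x)$. The limit is isolated in $\Gamma$ and is the action of a single class. So $\Theta(\lambda^nx)\equiv x$ for large $n$, and $\Theta'(0)\in\lambda^\Z$. After multiplying $g$ on the right by a power of $D$, we have $\Theta'(0)=1$. Lemma \ref{lemma identity} now gives $\tilde g=g$. By \eqref{eq cocycle} and the density of $X$, we also have
\begin{equation}\label{eq same H}
\tilde H_g=H_g\qquad(g\in\tilde G).
\end{equation}

\emph{Step 6: the covering.}
We view $\tilde\tau$ and $\tilde F$ in the model \eqref{eq affine} of $G$. Since $\tilde\tau$ has no fixed point, it is a translation by some non-zero $k\in\Z[1/d]$. The relation $\tilde F\tilde\tau\tilde F^{-1}=\tilde\tau^{\tilde d}$ shows that $\tilde F$ is $x\mapsto d^jx+a$ with $d^j=\tilde d$, so $j\ge1$. After conjugating by a power of $F$, we may assume that $k$ is an integer not divisible by $d$. Since $\Z[1/d]=\Z+(d^j-1)\Z[1/d]$, a further conjugation by a translation in $G$ makes $a$ an integer.

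Returning to the original coordinates of both maps, we obtain a $C^2$ diffeomorphism $\Pi$ of $\R$ with
\[
\Pi\tilde\tau=\tau^k\Pi,\qquad\Pi\tilde F=\tau^aF^j\Pi,\qquad\Pi(\tilde X)=X.
\]
It descends to a $C^2$ local diffeomorphism $\pi$ of $\T$ with $\pi\circ\tilde f=f^j\circ\pi$. The points of $\pi(\tilde O)$ are periodic and are eventually mapped into $O$. So $\pi(\tilde O)\subset O$ and $\tilde\chi=j\chi$.

By \eqref{eq def H}, \eqref{eq same H} and the cocycle identity for $c_0[\,\cdot\,]$, there is a $C^1$ function $v$ on $\R$ such that
\[
\tilde c_0[g]-c_0[\Pi g\Pi^{-1}]\circ\Pi=v\circ g-v\qquad(g\in\tilde G).
\]
For $g=\tilde\tau$ this says that $v$ is periodic. For $g=\tilde F$ it says that $(S_jc_0)\circ\pi-\tilde c_0=v\circ\tilde f-v$. Since $\tilde\chi=j\chi$ and $\tilde\alpha_{\max}=\amax$, we obtain \eqref{eq cover}.

In case (2) we have $m=1$. Then $\tilde G$ contains $D$ and acts transitively on $X$, so $\tilde G=G$. Comparing slopes and translations gives $j=1$ and $k\Z[1/d]=\Z[1/d]$. If $d$ is prime, then $k=\pm1$ and $\pi$ is a diffeomorphism.
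\end{proof}

To treat deformations we need the stability of (N1), a form of the locking property of Yuan and Hunt \cite{YH}. Recall that a map $f_1$ close to $f$ satisfies $f_1\circ\theta=\theta\circ f$ for a homeomorphism $\theta$ with $\|\theta-\mathrm{id}\|_\infty\le C\|f_1-f\|_\infty$. This homeomorphism is H\"older continuous, with exponent and constant independent of $f_1$. We use it to continue periodic orbits, homoclinic orbits and elements of $G$.

Let $O$ be any periodic orbit. Let $U$ be a neighborhood of $O$ on which $\dist(fx,O)\ge(\min f')\dist(x,O)$. For $\vartheta>0$, $\psi:=\dist(\cdot,O)^\vartheta$ and $\mu\in M(f)$, invariance gives $\mu(\psi)\ge(\min f')^\vartheta(\mu(\psi)-\mu(\T\setminus U))$. Hence
\begin{equation}\label{eq locking}
\mu\big(\dist(\cdot,O)^\vartheta\big)\le C\mu(\T\setminus U)\qquad(\mu\in M(f)).
\end{equation}

\begin{lemma}\label{lemma open}
If $(f,\phi)$ satisfies (N1), then every nearby pair $(f_1,\phi_1)$ satisfies (N1) with the orbit $\theta(O)$.
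\end{lemma}

\begin{proof}
Put $\phi_2:=\phi_1+\epsilon\dist(\cdot,\theta(O))$ and $E:=\phi_2\circ\theta-\phi$, where $\epsilon>0$ is small. The function $E$ is uniformly small and has bounded H\"older norm. By interpolation, its $C^\vartheta$ norm is small for some fixed $\vartheta>0$. After subtracting $\mu_O(E)$ and a coboundary of $C^1$ norm at most $C\|E\|_\infty$, it vanishes on $O$. So \eqref{eq locking} gives
\[
\mu(E)-\mu_O(E)\le C\|E\|_{C^\vartheta}\,\mu(c)\le\amax-\mu(\phi)\qquad(\mu\in M(f)).
\]
Thus $\mu_{\theta(O)}$ is maximizing for $(f_1,\phi_2)$. Apply Lemma \ref{lemma mane} to $\phi_2$ and add $\epsilon\dist(\cdot,\theta(O))$ to the resulting function.
\end{proof}

The series defining $V_0$ and the linearizing coordinate converge locally uniformly in the pair, together with their derivatives. Hence $\lambda$, $x(w)$, $A(w)$ and the values of $H_g'$ vary continuously under continuation.

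\begin{prop}\label{prop deformation}
Statement (2) of Theorem \ref{thm deformation} holds.
\end{prop}

\begin{proof}
Let $J$ be the set of $s$ for which every periodic orbit of $f_0$ and its continuation for $f_s$ have the same multiplier and the same Birkhoff sum. This set is closed and contains $0$. By the theorems of Liv\v sic and of Shub and Sullivan \cite{SS}, equality of these data implies that the conjugacy is a $C^2$ diffeomorphism and that the potentials correspond up to a coboundary. So the pairs with $s\in J$ are isomorphic to $(f_0,\phi_0)$ and satisfy (N1). It remains to show that $J$ is open.

Let $s_0\in J$ and let $s$ vary in a small interval around $s_0$. By Lemma \ref{lemma open} and Corollary \ref{cor actions}, the set $\Gamma$ does not depend on $s$. Each action is a continuous function of $s$ with values in this countable set, so it is constant.

At $s_0$ we have $\kappa(g)\ne0$ for some $g\in G$. Otherwise the identity $\kappa(gh)=H_g'(h0)h'(0)+\kappa(h)$ would show that every $H_g'$ vanishes on $X$. Then every $H_g$ would be constant, so $A(g0)+A(g^{-1}0)=0$, which is false for $g\notin\langle D\rangle$. By continuity, $\kappa(g)\neq0$ for $s$ near $s_0$.

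For $x\in X$ we have
\[
A(gD^nx)-A(g0)-A(x)=\lambda^n\big(\kappa(g)x+o(1)\big).
\]
The left side is constant under continuation, and hence so are $\lambda$ and $\kappa(g)x$. In the linearizing coordinates, the conjugacy between $f_{s_0}$ and $f_s$ is therefore linear on the dense set $X$. So it is a $C^2$ diffeomorphism and preserves multipliers. By \eqref{eq cocycle} it also preserves the functions $H_g$. A point of period $n$ lifts to the fixed point $x$ of some $g=F^{-n}\tau^l$, and $H_g(x)=\chi\cdot(n\amax-S_n\phi(x))$. Thus the Birkhoff sums are preserved too, and $s\in J$.
\end{proof}

\section{Generic pairs}\label{sec generic}

We use the following results from ergodic optimization. They are needed only for the density of (N1).

\begin{thm}\label{thm TPO}
The following statements hold.
\begin{itemize}
\item[(1)] (\cite{HLMXZ}, extending \cite{Contreras}) For $f\in\maps^2$, the potentials with a maximizing measure on a periodic orbit are dense in $C^1(\T)$.
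\item[(2)] (\cite{GSZ}) If $f$ is also real-analytic, they are dense in $C^r(\T)$ for every $1\le r\le\infty$.
\item[(3)] (\cite{HXY}) For an open and dense set of $f\in\maps^2$, the invariant measure of minimal Lyapunov exponent is unique and is supported on a periodic orbit.
\end{itemize}
\end{thm}

\begin{prop}\label{prop dense}
Statement (1) of Theorem \ref{thm deformation} holds.
\end{prop}

\begin{proof}
Openness is Lemma \ref{lemma open}. Suppose that $\mu_O$ is maximizing for $\phi$, and let $\omega\ge0$ be a smooth function with zero set $O$. By Lemma \ref{lemma mane}, $\phi-\epsilon\omega$ satisfies (N1) for every $\epsilon>0$. Since real-analytic maps are dense, parts (1) and (2) of Theorem \ref{thm TPO} give density among pairs.

For $\phi=-\log f'$, consider a small open subset of the set in Theorem \ref{thm TPO}(3). It is covered by countably many relatively closed sets, on each of which the continuation of one periodic orbit has minimal exponent. By Baire's theorem, one of them has an interior point $f$. Let $O$ be the corresponding orbit and $\chi$ its exponent. We claim that $(f,-\log f')$ satisfies (N1).

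Suppose not, and take $K,y_0,y_1$ from Lemma \ref{lemma loops}. Since $f$ is injective on $O$, we may assume that $y_0\notin O$. Choose $U$ as in \eqref{eq locking} with $y_0\notin\overline U$. Let $\omega:\T\to[0,1]$ be a smooth function that equals $0$ near $O$ and $1$ on a neighborhood of $\T\setminus U$.

Let $\rho>0$ be small. By porosity, we can cut $\T$ into arcs of length at most $C\rho$, each containing an arc of length $3\rho$ disjoint from $K$. On the middle third of each of these subarcs, add a non-negative bump to $-\rho\omega$, so that the integral over every arc of the partition becomes zero. Integrating, we obtain a smooth function $v$ on $\T$ that vanishes near $O$ and satisfies
\[
|v|\le C\rho^2,\qquad|v'|\le C\rho,\qquad|v''|\le C,\qquad v'=-\rho\omega\text{ within distance $\rho$ of }K.
\]
Put $f_1:=f\circ(\mathrm{id}+\delta v)$. We can fix $\delta>0$, independently of $\rho$, so that $O$ still has minimal exponent for $f_1$. This exponent is still $\chi$.

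The conjugacy $\theta$ fixes $O$ and moves points by at most $C\rho^2$. The function
\[
E:=\log f'\circ(\mathrm{id}+\delta v)\circ\theta-\log f'
\]
vanishes on $O$, is bounded by $C\rho^2$, and has bounded H\"older norm. Hence $|E|\le C\rho^{3/2}\dist(\cdot,O)^\vartheta$ for a fixed $\vartheta>0$.

Let $\mu$ be the measure on the periodic orbit that Lemma \ref{lemma loops} associates with the constant sequence $0$, for $\epsilon$ much smaller than $\rho$. Then $\mu(\log f')\le\chi+C\epsilon$ and $\mu(\T\setminus U)\ge1/n\ge\epsilon^{1-\eta}/C$. By \eqref{eq locking},
\begin{align*}
\mu(\log f_1'\circ\theta)&=\mu(\log f')+\mu(E)+\mu\big(\log(1+\delta v'\circ\theta)\big)\\
&\le\chi+C\epsilon+(C\rho^{3/2}-\delta\rho)\,\mu(\T\setminus U).
\end{align*}
If we choose first $\rho$ and then $\epsilon$ small enough, this is less than $\chi$. This contradicts the minimality of $O$ for $f_1$.
\end{proof}

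\begin{prop}\label{prop generic}
For each $1\le r\le\infty$, conditions (N1)--(N5) hold on a residual subset of $\maps^{r+1}\times C^r(\T)$. They hold for $(f,-\log f')$ for a residual set of $f\in\maps^2$.
\end{prop}

\begin{proof}
By Proposition \ref{prop dense}, it suffices to work in a small open set on which (N1) holds. There we identify the sets $W$ by continuation.

Let $w_1,\dots,w_k\in W$ be distinct. A homoclinic orbit accumulates only on $O$ and visits each of its points outside $O$ exactly once. Far in the past it follows the local inverse of $f$ near $O$. If two homoclinic orbits share a point of these backward tails, then they coincide. So each $w_i$ has a point $y_i$ with a neighborhood that contains no other point of $O\cup w_1\cup\dots\cup w_k$. We perturb inside these neighborhoods. This leaves $\chi$, $\lambda$, $\amax$ and the germ of the linearizing coordinate unchanged.

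By \eqref{eq def H}, the germ of $H_{g_w}$ at $0$ is the sum of $c_0$ along backward orbits close to $w$, minus the sum along backward orbits close to $O$. Hence the following operations are available, and each of them leaves the data of the other $w_l$ unchanged.
\begin{itemize}
\item[(a)] Changing $\phi(y_i)$ moves $A(w_i)$ through an interval.
\item[(b)] Changing $\phi'(y_i)$ moves $\kappa(w_i)$ through an interval and fixes $x(w_i)$.
\item[(c)] If $\phi$ is $C^2$, changing $\phi''(y_i)$ changes $H_{g_{w_i}}''(0)$ by a proportional non-zero amount and fixes $\kappa(w_i)$ and $x(w_i)$.
\item[(d)] Precomposing $f$ with a diffeomorphism that moves $y_i$ displaces the earlier points of $w_i$. This moves $x(w_i)$ through an interval.
\end{itemize}
When $\phi=-\log f'$, we carry out (a), (b) and (c) by changing $f'(y_i)$, $f''(y_i)$ and $f'''(y_i)$ respectively, keeping $f(y_i)$ and the lower derivatives fixed.

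The set where (N2) fails is a countable union of closed sets, one for each linear relation. They have empty interior by (a). A relation forbidden by (N5) has the form $\sum_iP_i(\lambda)x(w_i)=0$, where the $P_i$ are non-zero Laurent polynomials with non-negative integer coefficients. It defines a closed set, which has empty interior by (d).

If (N3) fails, then there are $w_1,\dots,w_k$ and a polynomial $R$ with integer coefficients such that
\[
R\big(\lambda,(x(w_i)),(\kappa(w_i))\big)=0\quad\text{and}\quad R\big(\lambda,(x(w_i)),\cdot\,\big)\text{ is not the zero polynomial}.
\]
Each of these countably many conditions defines a locally closed set. By (b) it has empty interior, so it is nowhere dense.

For (N4), take $g_i:=g_{w_i}$ for $i=1,2$ and $x:=x(w_1)$. We work in the open and dense set where $\kappa(w_1)\kappa(w_2)\ne0$. If $r\ge2$, then $\Delta'(0)$ depends continuously on the pair. By (c) it is non-zero on an open and dense set, and there (N4) holds.

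If $r=1$, or if $\phi=-\log f'$ with $f\in\maps^2$, consider for each $N$ the following open condition: for some $n\ge N$, the value $\Delta(\lambda^nx)$ is defined and $|\Delta(\lambda^nx)-\Delta(0)|>\lambda^n$. It holds for smooth pairs with $|x\Delta'(0)|>1$. These pairs are dense by (c), because $\phi''(y_1)$ can be changed arbitrarily by a $C^1$-small perturbation of $\phi$, and $f'''(y_1)$ by a $C^2$-small perturbation of $f$. The intersection over $N$ is a residual set on which (N4) holds.
\end{proof}

\begin{rem}
Only (N5) required a perturbation of the map. Thus, for every fixed $f\in\maps^2$, including $x\mapsto2x$, conditions (N1)--(N4) hold for a residual set of $\phi\in C^1(\T)$. By Theorem \ref{thm reconstruction}(2), the Birkhoff spectrum classifies these pairs up to covers, and up to isomorphism when the degree is prime.
\end{rem}

\emph{Proof of Theorem \ref{thm main}.}
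Let $\mathcal R$ be the set of pairs in $\maps^{r+1}\times C^r(\T)$ that satisfy (N1)--(N5). It is residual by Proposition \ref{prop generic}. Example \ref{ex cover} shows that (3) implies (2). Since (N1) forces $\amin<\amax$, (2) implies (1). Theorem \ref{thm reconstruction} shows that (1) implies (3), and gives the last two assertions.
\qed

\emph{Proof of Theorem \ref{thm lyapunov}.}
Let $\mathcal R'$ be the set of $f$ for which $(f,-\log f')$ satisfies (N1)--(N5). It is residual by Proposition \ref{prop generic}. If the Lyapunov spectra agree, apply Theorem \ref{thm reconstruction} to $(f,-\log f')$ and $(\tilde f,-\log\tilde f')$. Here $\tilde\chi=\chi=-\amax$, so the relation $\tilde\chi=j\chi$ in Step 6 gives $j=1$. Conversely, if $\pi\circ\tilde f=f\circ\pi$, then $\log\tilde f'$ is cohomologous to $\log f'\circ\pi$ by the chain rule, and Example \ref{ex cover} applies. The last assertion follows from Theorem \ref{thm reconstruction}(2).
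\qed

\emph{Proof of Theorem \ref{thm deformation}.}
Combine Propositions \ref{prop dense} and \ref{prop deformation}.
\qed

\end{document}
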